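\documentclass[centertags,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}
\newcommand{\loc}{{\rm loc}}
\newcommand{\ho}{\widehat\omega}
\newcommand{\DF}{\Delta_{\Fc}}
\newcommand{\NF}{\nabla_{\Fc}}

\title[Directed pluriharmonic currents]{Singular holomorphic foliations of codimension one: Directed pluriharmonic currents and unique ergodicity}
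\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Fc$ be a holomorphic foliation of codimension one, with arbitrary singularities, on a compact K\"ahler manifold of dimension at least $3$. We prove two statements:

$\bullet$ $\Fc$ directs a nonzero positive $\ddbar$-closed current of bidegree $(1,1)$;

$\bullet$ if $\Fc$ directs no positive closed current, then this current is, up to a constant, the only harmonic current for any K\"ahler metric, and all leaves equidistribute towards it.

The first statement fails in codimension two and on non-K\"ahler manifolds. These results solve the codimension one case of a problem of Dinh and Sibony.
\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020:} Primary: 37F75, 32U40; Secondary: 37A30, 58J35.

\tableofcontents

\section{Introduction}

\subsection{General setting and main results}

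The ergodic theory of a singular holomorphic foliation by curves is built on the positive $\ddbar$-closed currents which it directs. These are the complex counterparts of Garnett's harmonic measures \cite{Garnett}, and their existence is due to Berndtsson and Sibony \cite{BS}. They do not depend on a metric, and on a compact K\"ahler manifold they have a cohomology class. These features underlie the unique ergodicity theorems of Forn\ae ss--Sibony \cite{FS10} and Dinh--Nguy\^en--Sibony \cite{DNS22}, as well as Nguy\^en's theorem on the integrability of the holonomy cocycle \cite{Nguyen}. For recent progress on foliations by curves, see Chen \cite{Chen}.

When the leaves have dimension larger than one, Garnett's construction still gives currents $T$ whose densities on the plaques are harmonic for a chosen metric. The equation $\ddbar T=0$, however, requires pluriharmonic densities, and this is an overdetermined condition. Forn\ae ss, Sibony and Wold \cite{FSW} showed that it may have no positive solution; their example is a product of two foliations by curves. This led Dinh and Sibony \cite[Problem 10.1]{DS} to ask which objects should take the place of directed $\ddbar$-closed currents in an ergodic theory for leaves of higher dimension. The example has codimension two, so it leaves the following question open.

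\smallskip
\noindent{\bf Question.} {\it Does a singular holomorphic foliation of codimension one on a compact K\"ahler manifold direct a positive $\ddbar$-closed $(1,1)$-current? Do such currents govern the distribution of its leaves?}
\smallskip

We show that both answers are positive, whatever the singularities. This settles the problem of Dinh and Sibony in codimension one, where no substitute turns out to be needed. We do not address higher codimension.

Throughout the article, $(X,\omega_X)$ is a connected compact K\"ahler manifold of dimension $n\geq3$, and $\Fc$ is a holomorphic foliation of codimension one on $X$ with singular set $E$. We put $X_0:=X\setminus E$. A $(1,1)$-current $T$ on $X$ is {\it pluriharmonic} if $\ddbar T=0$, and {\it $\omega_X$-harmonic} if $\ddbar T\wedge\omega_X^{n-2}=0$. The remaining terminology is recalled in Section \ref{S:background}.

\begin{theorem}\label{T:existence}
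The foliation $\Fc$ directs a nonzero positive pluriharmonic $(1,1)$-current on $X$.
\end{theorem}

The K\"ahler hypothesis cannot be dropped, see Remark \ref{R:OT}.

Given a K\"ahler form on $X_0$, let $p_t(x,\cdot)$ be the minimal heat kernel of the leaf $L_x$ through $x$ for the induced metric. The {\it heat averages} of this leaf are the currents
\begin{equation}\label{e:averages}
T_{x,\lambda}:=\Big(\lambda\int_0^\infty e^{-\lambda t}p_t(x,\cdot)\,dt\Big)[L_x],\qquad\lambda>0.
\end{equation}
They describe the leafwise Brownian motion up to times of order $1/\lambda$.

\begin{theorem}\label{T:unique}
Assume that $\Fc$ directs no nonzero positive closed $(1,1)$-current. Then there is exactly one directed positive $\omega_X$-harmonic current $T$ of mass $1$. It is pluriharmonic, and hence independent of $\omega_X$ up to a constant factor. Moreover, the heat averages for $\omega_X$ satisfy $T_{x,\lambda}\to T$ as $\lambda\to0$, uniformly in $x\in X_0$.
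\end{theorem}

By \cite{Brunella}, the hypothesis holds for instance for the pull-back, by a linear projection $\P^n\dashrightarrow\P^2$, of a generic foliation of degree at least $2$. For leaves of dimension larger than one, the closest earlier result known to us is that of Deroin and Kleptsyn \cite{DK}. They consider nonsingular transversely conformal foliations of compact manifolds without invariant transverse measure, fix a metric, and show that each minimal set carries a single harmonic measure. Their work does not treat singularities or pluriharmonicity.

Pluriharmonicity has a consequence for the function theory of the leaves.

\begin{corollary}\label{C:leaves}
Under the hypothesis of Theorem \ref{T:unique}, the universal cover of $T$-almost every leaf carries a non-constant bounded holomorphic function.
\end{corollary}

Theorem \ref{T:existence} is contained in the following quantitative statement.

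\begin{theorem}\label{T:estimate}
There is a complete K\"ahler form $\ho$ on $X_0$ with the following properties, where heat averages, norms and the volume form $dV$ refer to $\ho$.
\begin{enumerate}
\item[1)] For every real test form $\psi$ of bidegree $(n-2,n-2)$ on $X_0$ and every $\lambda>0$,
\begin{equation}\label{e:main}
\text{\rm(the main estimate)}\qquad\int_{X_0}\big|\langle T_{x,\lambda},i\ddbar\psi\rangle\big|^2dV(x)\leq\lambda\,\|\dbar\psi\|_{L^2}^2 .
\end{equation}
\item[2)] For almost every $x\in X_0$, the family $(T_{x,\lambda})$ has bounded mass on $X$, and each of its cluster values as $\lambda\to0$ is a nonzero directed positive pluriharmonic current.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proofs}

Our proof shares a general principle with the work of Nguy\^en \cite{Nguyen}. In that paper the local estimates at the singular points are not strong enough, and the missing bound comes from a global fact: a $\ddbar$-closed current has the same intersection number with two cohomologous curves, because it annihilates $\ddbar$-exact forms. An identity of this kind does not depend on the nature of the singularities. We use it with smooth forms in place of curves. It then replaces the local study of the singularities entirely, and we need no normal form and no resolution.

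The main estimate is obtained in three steps.

$(i)$ For a smooth function $v$ on $X$, the form $i\ddbar v$ has self-intersection zero. Because the leaves have codimension one, it follows that the leafwise heat averages do not increase the {\it ambient} Dirichlet integral. This is a complex version of an argument of Cordes \cite{Cordes} and Talenti \cite{Talenti} on elliptic equations with measurable coefficients.

$(ii)$ A smooth $(1,1)$-form $S$ directed by $\Fc$ satisfies $S\wedge\ddbar S=0$. The number $\int S\wedge i\ddbar S\wedge\omega^{n-3}$ does not change when a $\ddbar$-closed form is added to $S$. We choose a coclosed representative and apply the Hodge--Riemann relations, in the spirit of Siu's proof that harmonic maps are pluriharmonic \cite{Siu}. By duality, the restriction of $i\ddbar\psi$ to the leaves is the leafwise Laplacian of a function with finite Dirichlet integral.

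$(iii)$ By $(i)$, the heat averages of such a Laplacian should tend to zero. The function given by $(ii)$ may be unbounded near $E$, so this requires a uniqueness theorem. The complete metric is used here.

For Theorem \ref{T:unique}, step $(i)$ shows that the heat averages of a test function cluster at a constant in the Sobolev space $W^{1,2}$. On the other hand, an $\omega_X$-harmonic current $T$ has finite energy, in a sense modelled on that of Forn\ae ss and Sibony \cite{FS05}. Hence $dT$ acts on $W^{1,2}$. When $dT\neq0$, this forces $T$ to give the same constant.

\subsection{Organization of the article}

Section \ref{S:background} introduces the complete metric and the averaging operators. In Section \ref{S:reduction}, Theorems \ref{T:existence} and \ref{T:estimate} are reduced to the main estimate. Steps $(i)$, $(ii)$ and $(iii)$ occupy Sections \ref{S:first}, \ref{S:second} and \ref{S:completion}. Section \ref{S:unique} proves Theorem \ref{T:unique}. Section \ref{S:leaves} contains the proof of Corollary \ref{C:leaves} and two remarks.

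\section{Background}\label{S:background}

\noindent{\bf Notation.} Functions are real-valued unless they are said to be holomorphic. The letter $c$ stands for positive constants that may change from line to line.

For a K\"ahler form $\omega$, we write $\omega^{[k]}:=\omega^k/k!$ and $dV:=\omega^{[n]}$, and we let $\Lambda$ be the adjoint of $\omega\wedge\cdot$. If $\omega=i\sum e_j\wedge\bar e_j$, the forms $e_J\wedge\bar e_K$ are declared orthonormal. The real part of the pointwise inner product is $(\cdot,\cdot)$, and $\|\cdot\|$ is the $L^2$ norm. We set $\nabla v:=\partial v$ and $\Delta v:=\Lambda(i\ddbar v)$. Thus $\int u\Delta v\,dV=-\int(\nabla u,\nabla v)\,dV$ when $u$ has compact support.

For real $(1,1)$-forms $\beta,\beta'$ and a $(2,1)$-form $\gamma$, the pointwise Hodge--Riemann relations read
\begin{align}
\beta\wedge\beta'\wedge\omega^{[n-2]}&=\big(\Lambda\beta\,\Lambda\beta'-(\beta,\beta')\big)\,dV,\label{e:HR2}\\
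i\gamma\wedge\bar\gamma\wedge\omega^{[n-3]}&=\big(|\Lambda\gamma|^2-|\gamma|^2\big)\,dV.\label{e:HR3}
\end{align}
To check the second one, write $\gamma=\gamma_0+\omega\wedge\xi$ with $\gamma_0$ primitive. Both sides equal $\big((n-1)(n-2)|\xi|^2-|\gamma_0|^2\big)dV$. We refer to \cite{Demailly} for Hodge theory and positive currents.

\subsection{Foliations and directed currents}

The foliation $\Fc$ is given locally by holomorphic $1$-forms $\alpha$ with $\alpha\wedge d\alpha=0$, which agree up to invertible factors. Their zeros form an analytic set $E$ of codimension at least $2$. The connected manifold $X_0$ is covered by {\it flow boxes} $\B\times\D$, where $\B$ is a ball in $\C^{n-1}$, with coordinates $(z,w)$ in which the {\it plaques} are the sets $\B\times\{w\}$.

A $(1,1)$-current $T$ is {\it directed} by $\Fc$ if $T\wedge\alpha=0$ for all local defining forms $\alpha$. By the Skoda--El Mir theorem, a directed positive closed current of finite mass on $X_0$ extends by zero to such a current on $X$.

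Let $\omega$ be a K\"ahler form on $X_0$. The form $\theta:=i\alpha\wedge\bar\alpha/|\alpha|^2$ is globally defined on $X_0$, and $\Lambda\theta=1$. For a form $\Psi$ of degree $2n-2$, define the function $\Psi_\Fc$ by $\theta\wedge\Psi=\Psi_\Fc\,dV$. The restriction of $\Psi$ to a leaf is then $\Psi_\Fc\,\omega^{[n-1]}$. Directed positive currents $T$ on $X_0$ correspond bijectively to positive Radon measures $\mu$ on $X_0$ through
\begin{equation}\label{e:T-mu}
\mu=T\wedge\omega^{[n-1]},\qquad\langle T,\Psi\rangle=\int\Psi_\Fc\,d\mu .
\end{equation}
The {\it mass} of $T$ is that of $\mu$. The Laplacian of the leaves is
\begin{equation}\label{e:DF}
\DF v:=\big(i\ddbar v\wedge\omega^{[n-2]}\big)_\Fc=\Delta v-(i\ddbar v,\theta).
\end{equation}
In a flow box it has the form $\sum a_{jl}(z,w)\,\partial^2/\partial z_j\partial\bar z_l$, where $(a_{jl})$ is smooth and positive definite. By Fubini's theorem, an equation $\DF u=g$ between locally integrable functions that holds in the sense of distributions also holds on almost every plaque.

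We denote by $\NF v$ the restriction of $\nabla v$ to the leaves. Let $\Cc_\Fc$ be the space of functions on $X_0$ that are continuous together with their leafwise derivatives of order at most $2$.

\subsection{A complete metric}

The potentials in the next lemma are those of Demailly \cite{Demailly82}. If $E$ is empty, we take $V=0$.

\begin{lemma}\label{L:metric}
There is a smooth function $V\geq0$ on $X_0$, tending to $+\infty$ at $E$, such that $\ho:=\omega_X-i\ddbar V$ has the following properties.
\begin{enumerate}
\item[1)] $\ho\geq\frac12\omega_X$, and the forms $\partial V$ and $\ddbar V$ are bounded with respect to $\ho$.
\item[2)] The leafwise Laplacian of $\ho$ satisfies $\DF V\leq-\frac12$ outside a compact set $K\subset X_0$.
\item[3)] For every $k\geq1$, there is a K\"ahler form $\ho_k=\omega_X-i\ddbar V_k$ on $X$, with $V_k$ smooth, which equals $\ho$ on $\{V<k\}$.
\end{enumerate}
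In particular, $\ho$ is complete and has finite volume.
\end{lemma}

\begin{proof}
Let $E_0:=E$ and let $E_{j+1}$ be the singular locus of $E_j$. Only finitely many of these sets are nonempty. For each of them, put
$$\rho_j:=\sum_\nu\chi_\nu^2\,|g_\nu|^2,\qquad\phi_j:=\log\rho_j .$$
Here $g_\nu$ is a system of generators of the ideal of $E_j$ on a chart, and the $\chi_\nu$ are finitely many cut-off functions, supported in these charts, without common zero. We scale them so that $\phi_j\leq-1$.

Convexity gives $i\ddbar\phi_j\geq\sum_\nu\rho_j^{-1}\chi_\nu^2|g_\nu|^2\,i\ddbar\log\chi_\nu^2$. On the support of $\chi_\nu$, both $|g_\nu|^2/\rho_j$ and $\chi_\nu^2\,\ddbar\log\chi_\nu^2$ are bounded. Hence $i\ddbar\phi_j\geq-c\,\omega_X$.

Let $V:=\epsilon\sum_j\log(-\phi_j)$, so that
$$\ho=\omega_X+\epsilon\sum_j\Big(\frac{i\ddbar\phi_j}{|\phi_j|}+\frac{i\partial\phi_j\wedge\dbar\phi_j}{\phi_j^2}\Big).$$
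Put $\kappa:=1+\frac1{4n}$. Recall that $i\ddbar\phi_j+i\partial\phi_j\wedge\dbar\phi_j=i\ddbar\rho_j/\rho_j$. For $\epsilon>0$ small and every $j$, we obtain
\begin{equation}\label{e:lower}
\ho\geq\kappa^{-1}\omega_X+\epsilon\,\frac{i\partial\phi_j\wedge\dbar\phi_j}{\phi_j^2}
\qquad\text{and}\qquad
\ho\geq\epsilon\,\frac{i\ddbar\rho_j}{\rho_j\phi_j^2}.
\end{equation}
The first inequality implies 1).

A point $p\in E$ is a smooth point of some $E_j$, of codimension at least $2$. So $i\ddbar\rho_j$ is positive definite on a field of complex $2$-planes near $p$. By \eqref{e:lower}, the ratio $\omega_X/\ho$ on these planes tends to $0$ at $p$. Each of them meets the tangent hyperplane of $\Fc$ in at least a line. Hence, near $E$, the restriction of $\omega_X$ to a leaf has one eigenvalue at most $1/4$ with respect to $\ho$, and the others are at most $\kappa$. Since $i\ddbar V=\omega_X-\ho$, we get there
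$$\DF V\leq\tfrac14+(n-2)\kappa-(n-1)\leq-\tfrac12 .$$

For 3), take $V_k:=\vartheta(V)$, where $\vartheta$ is smooth, concave, equal to the identity on $[0,k]$ and constant near $+\infty$. Then
$$\ho_k=(1-\vartheta')\,\omega_X+\vartheta'\,\ho-\vartheta''\,i\partial V\wedge\dbar V>0 .$$
All the $\ho_k$ have the volume of $\omega_X$, so $\ho$ has finite volume. It is complete because $V$ is an exhaustion with bounded gradient.
\end{proof}

Fix a smooth function $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$, and put $\zeta_k:=\zeta(V/k)$. This function has compact support in $\{V<k\}$, and
\begin{equation}\label{e:cutoff}
|\partial\zeta_k|_{\ho}+|\ddbar\zeta_k|_{\ho}+|\ddbar\zeta_k^2|_{\ho}\leq c/k .
\end{equation}

\subsection{Heat averages}

In this subsection $\omega$ is either $\omega_X$ or $\ho$. In both cases $\DF V$ is bounded from above.

Let $p_t$ be the minimal heat kernel of $\DF$ on the leaves. Let $m_{x,\lambda}$ be the measure associated by \eqref{e:T-mu} with the current \eqref{e:averages}. Its mass is at most $1$. For $f$ bounded and smooth on $X_0$, put
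$$A_\lambda f(x):=\int f\,dm_{x,\lambda}.$$
The function $u=A_\lambda f$ is bounded by $\sup|f|$. On every leaf it is a smooth solution of
\begin{equation}\label{e:resolvent}
\lambda u-\DF u=\lambda f,
\end{equation}
see \cite{Grigoryan}.

\begin{lemma}\label{L:bounded}
The function $A_\lambda f$ belongs to $\Cc_\Fc$. Every $u\in L^\infty(X_0)$ that satisfies \eqref{e:resolvent} in the sense of distributions equals $A_\lambda f$ almost everywhere. In particular, $m_{x,\lambda}$ is a probability measure.
\end{lemma}

\begin{proof}
The union of the leaves that meet a null set of plaques is a null set. So, after a modification on a null set, $u$ is a smooth solution on every leaf of a saturated set of full measure. We regard it as defined on this dense set only.

Let each of $u',u''$ be one of the functions $u$ and $A_\lambda f$, and put
$$q(x):=\limsup_{y\to x}u'(y)-\liminf_{y\to x}u''(y),$$
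where $y=x$ is allowed. The function $q$ is bounded and upper semicontinuous on $X_0$. For $\delta>0$, the function $q-\delta V$ therefore attains its maximum at some point $x_0$.

Choose two sequences tending to $x_0$ that realize the two limits. By interior elliptic estimates, after extraction, the restrictions of $u'$ and $u''$ to the plaques through these points converge in $C^2_\loc$. The limits $\tilde u',\tilde u''$ solve \eqref{e:resolvent} on the plaque of $x_0$, and $\tilde u'-\tilde u''\leq q$ with equality at $x_0$. So $\tilde u'-\tilde u''-\delta V$ has a maximum at $x_0$, and
$$\lambda q(x_0)=\DF(\tilde u'-\tilde u'')(x_0)\leq\delta\,\DF V(x_0)\leq c\delta .$$
Thus $q\leq\delta V+c\delta/\lambda$ everywhere. Letting $\delta\to0$ gives $q\leq0$.

This proves that $A_\lambda f$ is continuous and equal to $u$ almost everywhere. Its leafwise derivatives of all orders are locally bounded, hence also continuous. The last assertion is the case $u=f=1$.
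\end{proof}

\section{Proof of the existence theorem modulo the main estimate}\label{S:reduction}

In this section we use the metric $\ho$. We first check that no mass escapes to $E$.

\begin{lemma}\label{L:tight}
We have $\int V\,dm_{x,\lambda}\leq c+\lambda V(x)^2$, with $c$ independent of $x$ and $\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:metric}, $\DF V^2=2V\DF V+2|\NF V|^2\leq c-V$. So $u:=c+\lambda V^2$ satisfies $\lambda u-\DF u\geq\lambda V$. The function $q:=A_\lambda(\zeta_kV)-u$ is continuous and tends to $-\infty$ at $E$. At a point where it is maximal, $\lambda q\leq\DF q\leq0$. Hence $q\leq0$, and we let $k\to\infty$.
\end{proof}

\noindent{\bf End of the proof of Theorems \ref{T:existence} and \ref{T:estimate} modulo \eqref{e:main}.}
Put $\lambda_j:=j^{-2}$. For each test form $\psi$, estimate \eqref{e:main} shows that $\sum_j|\langle T_{x,\lambda_j},i\ddbar\psi\rangle|^2$ is finite for almost every $x$.

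If $\lambda_{j+1}\leq\lambda\leq\lambda_j$, then $m_{x,\lambda}\geq(\lambda/\lambda_j)\,m_{x,\lambda_j}$ by \eqref{e:averages}. Both are probability measures, so their difference has total variation at most $2(1-\lambda_{j+1}/\lambda_j)$, which tends to $0$. We apply this to countably many $\psi$ that are $C^2$-dense among the test forms supported in each $\{V<k\}$. It follows that, for almost every $x$,
\begin{equation}\label{e:ae}
\lim_{\lambda\to0}\langle T_{x,\lambda},i\ddbar\psi\rangle=0\quad\text{for every test form $\psi$ on $X_0$.}
\end{equation}

Fix such a point $x$. By Lemma \ref{L:tight}, every sequence $\lambda\to0$ has a subsequence along which $m_{x,\lambda}$ converges to a probability measure $\mu$ on $X_0$, against all bounded continuous functions. If $\Psi$ is a smooth form on $X$, then $\Psi_\Fc$ is bounded, because $\ho\geq\frac12\omega_X$. So the $T_{x,\lambda}$ have bounded mass on $X$. Along the subsequence they converge on $X$ to the nonzero directed positive current $T$ defined by \eqref{e:T-mu}.

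Now let $\psi$ be a smooth $(n-2,n-2)$-form on $X$. The forms $\psi$ and $d\psi$ are bounded for $\ho$. By \eqref{e:ae} and \eqref{e:cutoff},
$$0=\langle T,i\ddbar(\zeta_k\psi)\rangle=\langle T,\zeta_k\,i\ddbar\psi\rangle+O(1/k).$$
Letting $k\to\infty$ gives $\ddbar T=0$ on $X$. \hfill$\square$

\section{First cohomological relation: heat averages vs Dirichlet integral}\label{S:first}

Let $\omega$ be a K\"ahler form on a manifold of dimension $n$, and let $\Theta\geq0$ be a smooth $(1,1)$-form with $\Lambda\Theta=1$. Define
$$L_\Theta v:=\Delta v-(i\ddbar v,\Theta),\qquad D_\Theta v:=i\ddbar v-(i\ddbar v,\Theta)\,\Theta .$$
By \eqref{e:DF}, we have $L_\theta=\DF$.

\begin{lemma}\label{L:Cordes}
For smooth functions $v$ and $\chi$, with $\chi\geq0$ compactly supported,
\begin{multline}\label{e:Cordes}
\int\chi\big((L_\Theta v)^2+|D_\Theta v|^2\big)dV+2\int\big(\nabla(\chi L_\Theta v),\nabla v\big)dV\\
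\leq\int i\ddbar\chi\wedge i\partial v\wedge\dbar v\wedge\omega^{[n-2]}.
\end{multline}
\end{lemma}

\begin{proof}
Put $M:=i\ddbar v$ and $a:=(M,\Theta)$. Since $|\Theta|\leq1$, we have $|D_\Theta v|^2\leq|M|^2-a^2$. Since $a=\Delta v-L_\Theta v$, it follows that
$$(\Delta v)^2-|M|^2\leq2\,L_\Theta v\,\Delta v-(L_\Theta v)^2-|D_\Theta v|^2 .$$
By \eqref{e:HR2}, the left-hand side is the density of
$$M\wedge M\wedge\omega^{[n-2]}=-i\ddbar\big(i\partial v\wedge\dbar v\wedge\omega^{[n-2]}\big).$$
Multiply by $\chi$ and integrate by parts.
\end{proof}

On a compact manifold we may take $\chi=1$. The right-hand side of \eqref{e:Cordes} then vanishes, whatever $\Theta$ is.

\begin{proposition}\label{P:Dirichlet}
Let $\omega$ be $\omega_X$ or $\ho$. Let $f\in C_c^\infty(X_0)$ and $u:=A_\lambda f$. Then $u\in W^{1,2}_\loc(X_0)$ and
\begin{equation}\label{e:Dirichlet}
\lambda\|u-f\|^2+\lambda^{-1}\|D_\theta u\|^2+\|\nabla u\|^2\leq\|\nabla f\|^2 .
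\end{equation}
\end{proposition}

\begin{proof}
Let $\omega_k:=\omega_X$ in the first case and $\omega_k:=\ho_k$ in the second. Put
$$\sigma_k:=(1-1/k)\,\zeta_k,\qquad\Theta_k:=\sigma_k\theta+(1-\sigma_k)\,\omega_k/n .$$
The form $\Theta_k$ is smooth and positive definite on $X$, and has trace $1$ for $\omega_k$. Its eigenvalues are less than $1$, so $L_k:=L_{\Theta_k}$ is elliptic on the compact manifold $(X,\omega_k)$.

The operator $\lambda-L_k$ has index $0$ and is injective by the maximum principle. So there is a smooth $u_k$ with $L_ku_k=\lambda(u_k-f)$, and $|u_k|\leq\sup|f|$. Apply \eqref{e:Cordes} to $u_k$ with $\chi=1$, and use
$$2(\nabla u_k-\nabla f,\nabla u_k)\geq|\nabla u_k|^2-|\nabla f|^2 .$$
This gives \eqref{e:Dirichlet} with $u_k,\Theta_k,\omega_k$ in place of $u,\theta,\omega$.

On each compact subset of $X_0$, we have $\omega_k=\omega$ for large $k$, and $\Theta_k\to\theta$ with all derivatives. A subsequence of $(u_k)$ therefore converges weakly in $W^{1,2}_\loc(X_0)$ to a bounded distribution solution of \eqref{e:resolvent}. By Lemma \ref{L:bounded}, the limit is $u$. Inequality \eqref{e:Dirichlet} follows by lower semicontinuity.
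\end{proof}

\section{Second cohomological relation: a Poisson equation along the leaves}\label{S:second}

\begin{lemma}\label{L:Hodge}
Let $\omega$ be a K\"ahler form on $X$, and let $S$ be a smooth real $(1,1)$-form with $S\wedge\ddbar S=0$. There is a smooth function $b_S$, given by a linear operator applied to $S$, such that for all smooth functions $v$ and all smooth real $(n-2,n-2)$-forms $\psi$,
\begin{align}
\int_XS\wedge i\ddbar v\wedge\omega^{[n-2]}&=-\int_X(\nabla b_S,\nabla v)\,dV,\label{e:b1}\\
\Big|\int_XS\wedge i\ddbar\psi\Big|&\leq\|\nabla b_S\|\,\|\dbar\psi\|.\label{e:b2}
\end{align}
\end{lemma}

\begin{proof}
Let $G$ be the Green operator of $\partial\partial^*+\partial^*\partial=\dbar\,\dbar^*+\dbar^*\dbar$. Put
$$\beta:=\Re\big(\dbar^*\partial^*G^2\,\ddbar S\big),\qquad b_S:=\Lambda\beta .$$
Then $\beta$ is a real $(1,1)$-form, and the K\"ahler identities give
$$\ddbar\beta=\ddbar S,\qquad\partial^*\beta=\dbar^*\beta=0 .$$
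The form $S-\beta$ is $\ddbar$-closed, so it annihilates $\ddbar$-exact forms. We use this three times.

First, by \eqref{e:HR2} and $\partial^*\beta=0$,
$$\int S\wedge i\ddbar v\wedge\omega^{[n-2]}=\int\big(b_S\,\Delta v-(\beta,i\ddbar v)\big)dV=\int b_S\,\Delta v\,dV .$$
This is \eqref{e:b1}.

Second,
$$0=\int S\wedge i\ddbar S\wedge\omega^{[n-3]}=\int\beta\wedge i\ddbar\beta\wedge\omega^{[n-3]}=-\int i\partial\beta\wedge\overline{\partial\beta}\wedge\omega^{[n-3]}.$$
By \eqref{e:HR3}, this means that $\|\partial\beta\|=\|\Lambda\partial\beta\|$. The identity $[\Lambda,\partial]=i\dbar^*$ gives $\Lambda\partial\beta=\partial b_S$. Hence
\begin{equation}\label{e:key}
\|\partial\beta\|=\|\nabla b_S\|.
\end{equation}

Third,
$$\int S\wedge i\ddbar\psi=\int\beta\wedge i\ddbar\psi=-\int i\partial\beta\wedge\dbar\psi .$$
Together with \eqref{e:key}, this gives \eqref{e:b2}.
\end{proof}

\begin{proposition}\label{P:Poisson}
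Use the metric $\ho$, and let $\psi$ be a real test form of bidegree $(n-2,n-2)$ on $X_0$. There is $\varphi\in W^{1,2}_\loc(X_0)$ such that
$$\DF\varphi=(i\ddbar\psi)_\Fc\qquad\text{and}\qquad\|\nabla\varphi\|\leq\|\dbar\psi\| .$$
\end{proposition}

\begin{proof}
We first prove the statement for a K\"ahler form $\omega$ defined on all of $X$. Let $g:=(i\ddbar\psi)_\Fc$.

For $f\in C^\infty_c(X_0)$, the form $S:=f\theta$ is smooth on $X$. In a flow box, both $S$ and $\ddbar S$ contain the factor $dw\wedge d\bar w$. Hence $S\wedge\ddbar S=0$; this is where the integrability of $\Fc$ is essential. Lemma \ref{L:Hodge} gives, for all smooth $v$,
\begin{equation}\label{e:duality}
\int f\,\DF v\,dV=-\int(\nabla b_{f\theta},\nabla v)\,dV,\qquad\Big|\int fg\,dV\Big|\leq\|\nabla b_{f\theta}\|\,\|\dbar\psi\| .
\end{equation}
By density, the equality extends to $v\in W^{1,2}(X)$, with $\DF v$ taken in the sense of distributions.

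Consider the Hilbert space $W^{1,2}(X)/\R$ with the norm $\|\nabla\cdot\|$. By the inequality in \eqref{e:duality}, the map $b_{f\theta}\mapsto-\int fg\,dV$ is a well-defined linear form on a subspace, with norm at most $\|\dbar\psi\|$. By the theorems of Hahn--Banach and Riesz, it is represented by some $\varphi$ with $\|\nabla\varphi\|\leq\|\dbar\psi\|$. The equality in \eqref{e:duality} for $v=\varphi$ says that $\DF\varphi=g$ on $X_0$.

Now apply this to $\omega=\ho_k$, with $k$ so large that $\psi$ is supported in $\{V<k\}$. We obtain functions $\varphi_k$ that satisfy the required equation and inequality on $\{V<k\}$. Normalize them to have mean zero on a fixed ball. Since $X_0$ is connected, Poincar\'e's inequality shows that they are bounded in $W^{1,2}_\loc(X_0)$. Any weak limit is a solution.
\end{proof}

\section{Completion of the proof of the main estimate}\label{S:completion}

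In this section we use the metric $\ho$. We need a version of Lemma \ref{L:bounded} for unbounded solutions.

\begin{lemma}\label{L:Liouville}
Let $\lambda>0$. If $u\in W^{1,2}_\loc(X_0)$ satisfies $\|\nabla u\|<\infty$ and $\DF u=\lambda u$, then $u=0$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} {\it Local regularity.}

We work in a flow box. If $v$ and $\DF v$ are in $L^2_\loc$, then so are all leafwise derivatives of $v$ of order at most $2$. Indeed, the interior $W^{2,2}$ estimate holds on almost every plaque, with locally uniform constants, and we can integrate it in $w$.

This applies first to $u$. If $Y$ is a derivative with respect to any real coordinate, then
$$\DF(Yu)=\lambda\,Yu-\sum(Ya_{jl})\,\frac{\partial^2u}{\partial z_j\partial\bar z_l}\in L^2_\loc ,$$
so it also applies to $Yu$. Thus the leafwise derivatives of $u$ of order at most $2$ belong to $W^{1,2}_\loc$. Using a partition of unity and convolution in flow boxes, we find smooth functions $v_j$ such that $v_j\to u$ and $\DF v_j\to\lambda u$ in $W^{1,2}_\loc(X_0)$.

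\smallskip
\noindent{\bf Step 2:} {\it Integration.}

Apply \eqref{e:Cordes} to $v_j$, with $\Theta=\theta$ and $\chi=\zeta_k^2$. Drop the term $|D_\theta v_j|^2$ and let $j\to\infty$. By \eqref{e:cutoff},
$$\int\Big(\lambda^2\zeta_k^2u^2+2\lambda\zeta_k^2|\nabla u|^2+4\lambda\zeta_ku\,(\nabla\zeta_k,\nabla u)\Big)dV\leq\frac ck\,\|\nabla u\|^2 .$$
The third term of the integrand is at least $-\frac12\lambda^2\zeta_k^2u^2-8|\nabla\zeta_k|^2|\nabla u|^2$. Hence $\lambda^2\|\zeta_ku\|^2\leq(c/k)\|\nabla u\|^2$. Letting $k\to\infty$ gives $u=0$.
\end{proof}

\noindent{\bf End of the proof of the main estimate \eqref{e:main}.}
The function $g:=(i\ddbar\psi)_\Fc$ belongs to $C^\infty_c(X_0)$, and $\langle T_{x,\lambda},i\ddbar\psi\rangle=A_\lambda g(x)$. Let $\varphi$ be given by Proposition \ref{P:Poisson}.

There are $f_j\in C_c^\infty(X_0)$ with $f_j\to\varphi$ in $L^2_\loc$ and $\limsup\|\nabla f_j\|\leq\|\nabla\varphi\|$. To get them, truncate $\varphi$ at the levels $\pm j$, multiply by $\zeta_k$ with $k$ large, and regularize. Here we use that $\|\nabla\zeta_k\|\to0$, since the volume is finite.

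By \eqref{e:Dirichlet}, a subsequence of $A_\lambda f_j$ converges weakly in $W^{1,2}_\loc$ to a function $v$ such that
$$\lambda v-\DF v=\lambda\varphi,\qquad\lambda\|v-\varphi\|^2+\|\nabla v\|^2\leq\|\nabla\varphi\|^2 .$$
Put $y:=\lambda(v-\varphi)$. Then $\|\nabla y\|<\infty$ and $\lambda y-\DF y=\lambda\DF\varphi=\lambda g$. The function $A_\lambda g$ solves the same equation, and $\|\nabla A_\lambda g\|<\infty$ by \eqref{e:Dirichlet}. Lemma \ref{L:Liouville} gives $A_\lambda g=y$. Therefore
$$\|A_\lambda g\|^2=\lambda^2\|v-\varphi\|^2\leq\lambda\|\nabla\varphi\|^2\leq\lambda\|\dbar\psi\|^2 .$$
Theorems \ref{T:existence} and \ref{T:estimate} are now proved. \hfill$\square$

\section{Unique ergodicity}\label{S:unique}

In this section we use the metric $\omega:=\omega_X$, and {\it harmonic} means $\omega_X$-harmonic.

\subsection{Mass and energy of harmonic currents}

For pluriharmonic currents, the two assertions below go back to Skoda \cite{Skoda} and to Forn\ae ss--Sibony \cite{FS05} respectively. We need them for harmonic currents.

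\begin{lemma}\label{L:energy}
Let $T$ be a positive harmonic $(1,1)$-current on $X$, and let $\mu:=T\wedge\omega^{[n-1]}$.
\begin{enumerate}
\item[1)] Every ball of radius $r$ has $\mu$-measure at most $c\,r^{2n-2}$. In particular, $\mu(E)=0$.
\item[2)] There is a $(1,1)$-form $T_0$ with $L^2$ coefficients such that $dT=dT_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Take coordinates $x$ centered at a given point in which $\omega=i\sum dx_j\wedge d\bar x_j+O(|x|^2)$. Put $\rho^2:=|x|^2+r^2$. For $a>0$, the Euclidean trace of $i\ddbar(-\rho^{-2a})$ on any complex hyperplane is at least
$$a\rho^{-2a-2}\big(n-1-(a+1)|x|^2\rho^{-2}\big).$$
This is at least $r^2\rho^{-2n}$ for $a=n-2$, and at least $\frac14\rho^{3-2n}$ for $a=n-\frac52$. Replacing the Euclidean form by $\omega$ causes an error $O(\rho^{4-2n})$, which the second bound absorbs when $\rho$ is small.

Multiply $-\rho^{4-2n}-\rho^{5-2n}$ by a fixed cut-off function with small support. For small $r$, we get a smooth function $v$ on $X$ such that the trace of $i\ddbar v$ on every hyperplane is at least $-c$ everywhere, and at least $2^{-n}r^{2-2n}$ on $\{|x|<r\}$. The constants are uniform in $r$ and in the center.

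By \eqref{e:HR2}, the density of $T\wedge i\ddbar v\wedge\omega^{[n-2]}$ with respect to $\mu$ is a convex combination of such traces. Its integral is zero, and the bound follows. Since $E$ has zero $(2n-2)$-dimensional Hausdorff measure, $\mu(E)=0$.

2) Let $T_s$, for $0<s<1$, be the image of $T$ under the heat semigroup of the Hodge Laplacian. This semigroup commutes with $\partial$, $\dbar$ and $\omega\wedge\cdot$. So $T_s$ is a smooth real $(1,1)$-form with $\ddbar T_s\wedge\omega^{n-2}=0$, and $\int T_s\wedge\omega^{[n-1]}=\mu(X)$.

We use the short time expansion of the heat kernel \cite[Theorems 2.26 and 2.30]{BGV}. The kernel is the sum of a non-negative multiple of parallel transport along short geodesics and a remainder bounded by $c\,\big(s^{1-n}e^{-d(x,y)^2/(cs)}+1\big)$. Parallel transport preserves positive $(1,1)$-forms, because $\omega$ is K\"ahler. By 1), the integral of the remainder against $\mu$ is bounded. Hence $S_s:=T_s+c\,\omega$ is positive for some $c$ independent of $s$.

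Choose $u_s$ so that $R_s:=S_s-i\ddbar u_s$ has constant trace $\tau$. This constant does not depend on $s$. By Stokes' theorem and \eqref{e:HR2},
$$0\leq\int S_s\wedge S_s\wedge\omega^{[n-2]}=\int R_s\wedge R_s\wedge\omega^{[n-2]}=\tau^2\int dV-\|R_s\|^2 .$$
So $(R_s)$ is bounded in $L^2$, and $dR_s=dT_s$. Take for $T_0$ a weak limit as $s\to0$.
\end{proof}

\begin{lemma}\label{L:invariance}
Let $T$ be a directed positive harmonic current of mass $1$, and let $\mu:=T\wedge\omega^{[n-1]}$. Let $f\in C_c^\infty(X_0)$ and $u:=A_\lambda f$. Then, with $c$ independent of $\lambda$,
$$\int|\NF u|^2d\mu\leq c\lambda,\qquad\text{and}\qquad\int\DF(\xi u)\,d\mu=0\quad\text{for all }\xi\in C^\infty(X).$$
\end{lemma}

\begin{proof}
We have $\int\DF v\,d\mu=0$ for smooth $v$. By regularization, the same holds for compactly supported $v\in\Cc_\Fc$.

The number $\int T\wedge\ho_k\wedge\omega^{[n-2]}$ equals $n-1$ for every $k$, since $\ho_k-\omega$ is $\ddbar$-exact. So $T\wedge\ho\wedge\omega^{[n-2]}$ has finite mass on $X_0$, and \eqref{e:cutoff} gives
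\begin{equation}\label{e:cutoff-mu}
\lim_{k\to\infty}\int\big(|\NF\zeta_k|^2+|\DF\zeta_k|+|\DF\zeta_k^2|\big)d\mu=0 .
\end{equation}
Expanding $\int\DF(\zeta_k^2u^2)\,d\mu=0$ and using the Cauchy--Schwarz inequality, we get
$$\int\zeta_k^2|\NF u|^2d\mu\leq\int\big(2|u\,\DF u|+16u^2|\NF\zeta_k|^2+u^2|\DF\zeta_k^2|\big)d\mu .$$
Since $|u|\leq\sup|f|$ and $|\DF u|\leq2\lambda\sup|f|$, the first assertion follows from \eqref{e:cutoff-mu}. The second one follows by letting $k\to\infty$ in $\int\DF(\zeta_k\xi u)\,d\mu=0$.
\end{proof}

\subsection{Limits of heat averages}

From now on we assume that $\Fc$ directs no nonzero positive closed $(1,1)$-current.

\begin{lemma}\label{L:constant}
For every $f\in C^\infty_c(X_0)$, there are a sequence $\lambda_j\to0$ and a constant $c_f\in\R$ such that $A_{\lambda_j}f\to c_f$ weakly in $W^{1,2}_\loc(X_0)$.
\end{lemma}

\begin{proof}
By \eqref{e:Dirichlet}, some sequence $A_{\lambda_j}f$ converges weakly to a bounded function $v$ with $\|\nabla v\|<\infty$ and $D_\theta v=0$.

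In a flow box, $D_\theta v$ and $i\ddbar v$ differ only in the coefficient of $dw\wedge d\bar w$. So the functions $\partial v/\partial z_l$ are holomorphic. Therefore $s:=\NF v$ is a holomorphic section of the cotangent bundle of $\Fc$ over $X_0$. Moreover, in each flow box we have almost everywhere
$$v=2\Re H(z,w)+h(w),$$
where $H$ is holomorphic and $s=\partial_zH$. Replace $v$ by its essential upper limit at each point. It is then upper semicontinuous and has this form everywhere. In particular, it is pluriharmonic on every leaf.

For $\delta>0$, the function $v-\delta V$ attains its maximum. At such a point the leafwise Laplacian of $V$ for the metric $\ho$ is non-negative. So the point lies in the compact set $K$ of Lemma \ref{L:metric}. Letting $\delta\to0$, we see that $v$ attains its supremum on $K$. By the maximum principle, $s$ vanishes on a plaque.

Suppose that $s\not\equiv0$. This plaque then lies in an irreducible component of $\{s=0\}$, which is an invariant hypersurface of $X_0$. By the Remmert--Stein theorem, its closure is a hypersurface of $X$. The current of integration on it is directed, positive and closed, a contradiction.

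So $s=0$, and $v$ depends locally only on $w$. Then $i\partial v\wedge\dbar v$ is a directed positive closed current of finite mass on $X_0$. It must vanish, so $v$ is constant.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:unique}}

Let $\Kc$ be the compact convex set of directed positive harmonic currents of mass $1$. By Theorem \ref{T:existence}, it contains a pluriharmonic current. We show that it has only one extreme point.

Fix $f\in C^\infty_c(X_0)$, and let $u_j:=A_{\lambda_j}f$ and $c_f$ be as in Lemma \ref{L:constant}. Let $T$ be an extreme point of $\Kc$, and let $\mu:=T\wedge\omega^{[n-1]}$. After extraction, $u_j$ converges to some $f^*$ in the weak-$*$ topology of $L^\infty(\mu)$. For $\xi\in C^\infty(X)$, Lemma \ref{L:invariance} gives
$$\int u_j\,\DF\xi\,d\mu=-\int\big(\xi\,\DF u_j+2(\NF\xi,\NF u_j)\big)d\mu\longrightarrow0 .$$
So $f^*T$ is harmonic. As $T$ is extremal and $f^*$ is bounded, $f^*$ is constant $\mu$-almost everywhere. The case $\xi=1$ of Lemma \ref{L:invariance} gives $\int u_j\,d\mu=\int f\,d\mu$. Hence $f^*=\int f\,d\mu$.

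The current $T$ has no mass on $E$, so by hypothesis it is not closed on $X_0$. Choose a test form $\eta$ of degree $2n-3$, supported in a flow box, with $\langle T,d\eta\rangle\neq0$. Let $T_0$ be given by Lemma \ref{L:energy}. For smooth $u$,
\begin{equation}\label{e:test}
\int\big(u\,(d\eta)_\Fc+(du\wedge\eta)_\Fc\big)d\mu=\int T_0\wedge d(u\eta).
\end{equation}
The left-hand side involves only leafwise derivatives of $u$. By convolution, \eqref{e:test} therefore holds for all $u\in\Cc_\Fc\cap W^{1,2}_\loc$, and in particular for $u_j$.

As $j\to\infty$, the left-hand side tends to $f^*\langle T,d\eta\rangle$, by Lemma \ref{L:invariance}. The right-hand side tends to $c_f\langle T,d\eta\rangle$, by Lemma \ref{L:constant}. Thus
$$\int f\,d\mu=c_f .$$
The constant $c_f$ was chosen independently of $T$. Since $\mu(E)=0$, all extreme points of $\Kc$ coincide. By the Krein--Milman theorem, $\Kc$ consists of a single current $T$, which is pluriharmonic.

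Finally, let $\xi\in C^\infty(X)$. The function $\DF\xi$ is bounded, so Lemma \ref{L:bounded} gives $\xi=A_\lambda(\xi-\lambda^{-1}\DF\xi)$. Hence
$$\big|\langle T_{x,\lambda},i\ddbar\xi\wedge\omega^{[n-2]}\rangle\big|=|A_\lambda\DF\xi(x)|\leq2\lambda\sup|\xi| .$$
If $\lambda_j\to0$ and the points $x_j\in X_0$ are arbitrary, every cluster value of $(T_{x_j,\lambda_j})$ thus lies in $\Kc$, and so equals $T$. \hfill$\square$

\section{Function theory of the leaves and concluding remarks}\label{S:leaves}

\noindent{\bf Proof of Corollary \ref{C:leaves}.}
As in \cite{Garnett}, disintegrate $T$ in a flow box:
$$T=\int h_w\,[\B\times\{w\}]\,d\nu(w).$$
Since $\ddbar T=0$, the density $h_w$ is a positive pluriharmonic function for $\nu$-almost every $w$. By uniqueness of the disintegration, the transverse measures of two overlapping boxes are equivalent, and their densities are proportional on almost every plaque. So, on $T$-almost every leaf $L$, the forms $d\log h_w$ glue together. Consequently $h_w$ continues to a positive pluriharmonic function $h$ on the universal cover of $L$.

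The restriction of $T$ to the union of the leaves on which $h$ is constant is closed on $X_0$. It therefore vanishes. On the other leaves, write $h=\Re H$ with $H$ holomorphic. The function $e^{-H}$ is bounded and non-constant. \hfill$\square$

\begin{remark}\label{R:OT}
Theorem \ref{T:existence} fails on non-K\"ahler manifolds, even without singularities. Let $\mathbb H$ be the upper half-plane. Oeljeklaus and Toma \cite{OT} construct compact threefolds as quotients of $\mathbb H^2\times\C$ by groups of maps
$$(z_1,z_2,w)\mapsto(a_1z_1+b_1,\ a_2z_2+b_2,\ a_3w+b_3),$$
with $a_1,a_2>0$ and $b_1,b_2\in\R$. The foliation $dw=0$ descends to the quotient, and so does the form
$$\psi:=\frac{i\,dz_1\wedge d\bar z_2}{\Im z_1\,\Im z_2}.$$
On the leaves, $i\ddbar\psi$ is a nonzero constant multiple of the Poincar\'e volume form of $\mathbb H^2$. Hence $\langle T,i\ddbar\psi\rangle\neq0$ for every nonzero directed positive current $T$.
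\end{remark}

\begin{remark}
It is conjectured that a codimension one foliation on a projective manifold is either transversely projective or the pull-back of a foliation on a surface, see \cite{CLLPT}. In the second case the leaves are themselves foliated by algebraic varieties. In the situation of Corollary \ref{C:leaves}, the level sets of $H$ define a canonical holomorphic foliation of codimension one on almost every leaf, which is a natural candidate. We do not know whether its leaves are algebraic when $\Fc$ is not transversely projective.
\end{remark}

\end{document}
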